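\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\DP}{\mathsf{DP}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\enc}{enc}

\title{Two Runs Compared: Edit Distance and Conjugacy of Transducers,\\
and Traces That Separate Conjugacy Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aiswarya, Manuel and Sunny proved that the edit distance between two functional transducers is computable and that
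conjugacy of a rational relation is decidable, and they left the complexity open: how hard is it to tell that the
distance is finite, to find its value, and to tell that the two outputs are always cyclic shifts of each other? We
settle these three questions. Finiteness is $\NL$-complete, and a finite distance is at most ten times the number of
states of the product automaton. Comparing the distance with a given number is $\coNP$-complete, or $\NL$-complete when
the number is fixed, and recognizing its exact value is $\DP$-complete. Conjugacy is $\NL$-complete. The method for the
distance comes from a recent analysis of byte-pair encoding, which reads the drift between two runs off the components
of their product. The conjugacy test rests on a further theorem: two words are conjugate as soon as they have equal
traces under every substitution of $6\times6$ matrices. This theorem extends to free groups, whose conjugacy classes are
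separated by the traces of $\SL_{12}(\C)$. That settles the problem, studied by Lawton, Louder and McReynolds, of whether
one dimension suffices. It follows that non-conjugate elements of a free group remain non-conjugate in a finite quotient
of order polynomial in their length.
\end{abstract}

\section{Introduction}

A finite-state transducer reads one word and writes another. Two transducers that are not equivalent may still be nearly
so. Aiswarya, Manuel and Sunny~\cite{ams-edit} measured this by the supremum, over all inputs, of the edit distance
between the two outputs, and proved that supremum computable. Its finiteness comes down to conjugacy of the outputs along
loops, and a companion paper~\cite{ams-conj} shows it decidable whether all pairs of a rational relation are conjugate.
Both procedures expand a rational expression into a sum of sum-free expressions, at a cost that is at least exponential,
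and the complexity of the problems was left open. It has since been determined for the Hamming distance~\cite{dhjv},
where letters do not move. For the edit distance three things were missing: an efficient test for finiteness, the cost of
the exact value, and an efficient test for conjugacy.

We start from one special case. Nidh\"ogg~\cite{ripple} decides in polynomial time whether prepending a symbol changes a
byte-pair tokenization by a bounded number of edits. The idea is to run two copies of an automaton side by side, to ask
in each strongly connected component of the product whether the two runs stay a fixed shift apart, and to control that
shift by giving the states phases in a periodic word. Two features of byte-pair encoding are used there. A common token
boundary resets both runs, and once those boundaries are removed every component of a bounded product is a single cycle.
General transducers have neither feature. We show that shifts and phases are enough without them.

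Conjugacy of a whole relation needs one more tool, because the rotation may grow with the pair. We turn conjugacy into a
linear condition of fixed dimension. That step also answers a question about free groups. Horowitz~\cite{horowitz}
constructed non-conjugate elements that have equal traces in every representation into $\SL_2(\C)$. Whether such elements
exist in every dimension was unknown~\cite{anderson,llm}. They do not.

The contributions are:
\begin{itemize}
\item The distance is finite exactly when the cycles of the product preserve length and each component has a valid shift
(Theorem~\ref{thm:finite}). A valid shift can be taken linear in the component, so finiteness is $\NL$-complete
(Theorem~\ref{thm:nl}). So is approximate functionality, which was shown decidable in~\cite{fjms}
(Corollary~\ref{cor:functional}).
\item A finite distance is attained by a pair of polynomial length (Lemma~\ref{lem:short}). The threshold problem is
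$\coNP$-complete and the exact value is $\DP$-complete (Theorem~\ref{thm:value}).
\item Traces of $6\times6$ matrices separate cyclic words (Theorem~\ref{thm:trace}). Conjugacy of a rational relation
therefore has a test set of polynomial size, and it is $\NL$-complete (Theorem~\ref{thm:conj}).
\item One representation into $\SL_{12}(\C)$ separates all conjugacy classes of a free group of finite rank by its traces
(Theorem~\ref{thm:free}), and the conjugacy separability growth of such a group is polynomial
(Corollary~\ref{cor:quotient}).
\end{itemize}

Table~\ref{tab:results} collects the complexity results. Lemmas~\ref{lem:edit}, \ref{lem:lag} and~\ref{lem:deck} are
known, the last being a theorem of Gr\"unbaum and Moore~\cite{gm} and of Pebody~\cite{pebody}, and they are proved here
for completeness. The path decomposition of Lemma~\ref{lem:test} follows Plandowski~\cite{plandowski}, and the passage
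from a separating representation to small finite quotients follows~\cite{llm}. To our knowledge the six theorems are new.
Section~\ref{sec:related} sets them beside the closest earlier work.

\begin{table}[t]
\centering
\begin{tabular}{@{}llll@{}}
\toprule
question & hypothesis & cost & statement\\
\midrule
is the diameter finite & every pair automaton & $\NL$-complete & Theorem~\ref{thm:nl}\\
is it at most $k$ & $k$ fixed & $\NL$-complete & Theorem~\ref{thm:value}\\
is it at most $k$ & $k$ in the input & $\coNP$-complete & Theorem~\ref{thm:value}\\
is it equal to $k$ & $k$ in the input & $\DP$-complete & Theorem~\ref{thm:value}\\
is every pair conjugate & every pair automaton & $\NL$-complete & Theorem~\ref{thm:conj}\\
\bottomrule
\end{tabular}
\caption{The complexity results. Every lower bound holds for two sequential transducers with the same domain and binary
alphabets.}
\label{tab:results}
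\end{table}

\section{Pair automata}\label{sec:pairs}

Words are over a finite alphabet $\Sigma$, which is part of the input. We write $u[i]$ for the $i$th letter of $u$ and
$u[i..j]$ for a factor. The edit distance $d(u,v)$ is the least number of insertions, deletions and substitutions of
letters that turn $u$ into $v$. Two words are \emph{conjugate} if they are $xy$ and $yx$ for some $x$ and $y$.

\begin{definition}[Pair automaton]
A \emph{pair automaton} $\A$ is a finite directed graph with initial and final states, each edge labeled by an element of
$(\Sigma\cup\{\varepsilon\})^2$. A path $\pi$ writes a word $u_\pi$ on the first tape and a word $v_\pi$ on the second.
The pair $(u_\pi,v_\pi)$ is \emph{accepted} if $\pi$ leads from an initial to a final state. The \emph{diameter}
$\Delta(\A)$ is the supremum of $d(u,v)$ over the accepted pairs, and zero if there are none. We call $\A$
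\emph{conjugate} if the two words of every accepted pair are conjugate.
\end{definition}

Pair automata accept exactly the rational relations. The number of states is $n$ throughout, and a \emph{component} is a
strongly connected component. We use freely that $\NL$ is closed under complement, and hence under logarithmic-space
computations with an $\NL$ oracle~\cite{immerman,szel}. Reachability and shortest distances are thus available, and we
assume that every state lies on an accepting path.

A \emph{transducer} is a finite automaton whose edges read a letter or nothing and write a word, with a further word
written on acceptance. It is \emph{functional} if no input has two outputs, and \emph{sequential} if it is deterministic
on its input. Run two transducers on a common input, forget the input, and subdivide the edges that write several
letters. The result is their \emph{product}, a pair automaton that can be built in logarithmic space. For two functional
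transducers with the same domain, the distance of~\cite{ams-edit} is the diameter of the product. Unequal domains are at
infinite distance by convention. For sequential transducers equality of the domains is itself in $\NL$, so the upper
bounds below apply to them with no promise.

For words $u$ and $v$ put $D(i,j)=d(u[1..i],v[1..j])$. For $i,j\ge1$ this table satisfies
\begin{equation}\label{eq:rec}
D(i,j)=\min\bigl\{D(i-1,j)+1,\ D(i,j-1)+1,\ D(i-1,j-1)+[u[i]\ne v[j]]\bigr\}.
\end{equation}

\begin{lemma}[Untouched factors and diagonals]\label{lem:edit}
(i) Let $d(u,v)\le k$, and mark $k+1$ disjoint nonempty factors of $u$. Then there are a marked factor and an integer $h$
with $|h|\le k$ such that $u[i]=v[i-h]$ at every position $i$ of that factor.
(ii) $D(i,j)\ge D(i-1,j-1)$, with equality when $u[i]=v[j]$.
\end{lemma}

\begin{proof}
(i) An edit deletes or substitutes a letter of $u$, or inserts a letter at one place, so it disturbs at most one marked
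factor. Some marked factor is undisturbed. It appears in $v$, displaced by the net effect of the insertions and deletions
before it. (ii) By the triangle inequality each of the three terms in~\eqref{eq:rec} is at least $D(i-1,j-1)$, and the
third equals it when the letters agree.
\end{proof}

The \emph{lag} of a path $\pi$ is $|u_\pi|-|v_\pi|$. We call $\A$ \emph{balanced} if every closed path has lag zero.

\begin{lemma}[Lag]\label{lem:lag}
If $\A$ is not balanced, its diameter is infinite. If it is balanced, every path has lag less than $n$ in absolute value.
Inside a component of $m$ states the lag then depends only on the two ends of the path and is less than $m$ in absolute
value.
\end{lemma}

\begin{proof}
Repeating a closed path of nonzero lag inside an accepting path makes $\bigl||u|-|v|\bigr|\le d(u,v)$ unbounded. In a
balanced automaton, deleting closed subpaths keeps the lag and leaves a simple path. Two paths with the same ends inside a
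component are closed by the same return path, so they have the same lag.
\end{proof}

\section{Valid shifts: finiteness decided}\label{sec:finite}

Let $\A$ be balanced and let $C$ be a component with $m$ states. Fix a base state $q_0$ of $C$. For $q$ in $C$ let
$\delta(q)$ be the lag of the paths from $q_0$ to $q$.

\begin{definition}[Valid shift]
Let $\pi$ be a path inside $C$ that starts at $p$. A position $i$ of $u_\pi$ and a position $j$ of $v_\pi$ are at
\emph{shift} $\delta(p)+i-j$. They form a \emph{mismatch} if $u_\pi[i]\ne v_\pi[j]$. An integer $s$ is \emph{valid} for
$C$ if no path inside $C$ has a mismatch at shift $s$.
\end{definition}

The shift of two written letters does not change when the path is extended inside $C$. Indeed, putting a path $\rho$ in
front raises $i-j$ by the lag of $\rho$ and lowers the value of $\delta$ at the start by the same amount.

A component may have no valid shift although each of its simple cycles has one. Take two cycles through $q_0$, one writing
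$(ab,ba)$ and the other $(bc,cb)$. A shift valid on all powers of their concatenation would make $abbc$ and $bacb$
conjugate, and they are not.

\begin{lemma}[Small shifts]\label{lem:small}
If $C$ has a valid shift, it has one of absolute value less than $4m$.
\end{lemma}

\begin{proof}
If no edge inside $C$ writes a letter, zero is valid. Otherwise, by balance, every state of $C$ lies on closed paths that
write arbitrarily many letters on both tapes. Let $s$ be valid with $|s|\ge4m$. Exchanging the tapes negates all shifts,
so we may assume $s=-h$ with $h\ge4m$. On a path inside $C$ that starts at $q_0$ we then have $u[i]=v[i+h]$ whenever both
letters exist.

Fix a closed path $\gamma'$ at $q_0$ with $|v_{\gamma'}|\ge h$, and put $z=v_{\gamma'}[1..h]$. Let $\gamma$ be any closed
path at $q_0$ with $|u_\gamma|\ge h$. Since $|u_\gamma|=|v_\gamma|$, validity on $\gamma\gamma'$ says that $u_\gamma$ ends
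in $z$.

Call a closed path at $q_0$ \emph{short} if it has fewer than $2m$ edges. Let $x$ and $x'$ be nonempty words written on
the first tape by short paths. Applying the last paragraph to powers of these paths shows that $z$ ends in $x$ and in
$x'$ and has the periods $|x|$ and $|x'|$. As $|x|+|x'|<|z|$, the theorem of Fine and Wilf~\cite{finewilf} gives $z$ the
period $\gcd(|x|,|x'|)$. So $x$ and $x'$ have the same primitive root. Every edge of $C$ lies on a short path, so some
short path writes a letter on the first tape. Hence there is one primitive word $r$, with $1\le|r|<2m$, such that every
short path writes a power of $r$ on the first tape.

For each state $q$ of $C$ choose shortest paths $\alpha_q$ from $q_0$ to $q$ and $\beta_q$ from $q$ to $q_0$. Let the
\emph{phase} $\varphi(q)\in\{0,\dots,|r|-1\}$ be $|u_{\alpha_q}|$ modulo $|r|$. For an edge $e$ of $C$ from $p$ to $q$,
both $\alpha_pe\beta_q$ and $\alpha_q\beta_q$ are short. Therefore the letter that $e$ writes on the first tape, if any,
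is $r[\varphi(p)+1]$, and $\varphi(q)\equiv\varphi(p)+|u_e|\pmod{|r|}$. So on every path inside $C$ the first tape has
period $|r|$.

It follows that $t+|r|$ is valid whenever $t$ is. Given positions $i$ and $j$ at shift $t+|r|$, extend the path to the
left until the position $i-|r|$ exists. That position is at shift $t$ from $j$, so $u[i]=u[i-|r|]=v[j]$. Starting from
$s$ and adding $|r|<2m$ repeatedly, we reach a valid shift in $(-4m,0]$.
\end{proof}

\begin{theorem}[Finite diameter]\label{thm:finite}
The diameter of $\A$ is finite exactly when $\A$ is balanced and every component has a valid shift. In that case
$\Delta(\A)\le10n$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:lag} we may assume that $\A$ is balanced.

Suppose that every component has a valid shift. Consider a path from $p$ to $q$ inside a component of $m$ states, writing
$(u,v)$, and take a valid $s$ with $|s|<4m$. Put $h=\delta(p)-s$. Lay $u$ on the integer interval $(h,h+|u|]$ and $v$ on
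$(0,|v|]$. By validity the two words agree where the intervals overlap, so $d(u,v)$ is at most the size of the symmetric
difference of the intervals. Their left ends are $|\delta(p)-s|$ apart and their right ends are $|\delta(q)-s|$ apart.
Hence $d(u,v)\le10m-4$. An accepting path visits each component at most once, and each edge between two components costs
at most one edit. Summing gives $\Delta(\A)\le10n$.

Suppose that a component $C$ has no valid shift, and fix $k\ge0$. For each $s$ with $|s|\le k+n$ choose a path inside $C$
with a mismatch at shift $s$. Join these paths into one closed path $\gamma$ at $q_0$, which then has a mismatch at each
of these shifts. Take an accepting path $\alpha\gamma^{k+1}\beta$, let $(u,v)$ be its pair, and let $\lambda$ be the lag
of $\alpha$, so that $|\lambda|<n$.

If $d(u,v)\le k$, Lemma~\ref{lem:edit}(i) gives a copy of $u_\gamma$ on which $u[i]=v[i-h]$, with $|h|\le k$. The path
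before that copy of $\gamma$ has lag $\lambda$. Positions counted from the start of the copy therefore differ by
$h-\lambda$ when their positions in $u$ and $v$ differ by $h$. So $\gamma$ has no mismatch at shift $h-\lambda$, against
its construction. Thus $d(u,v)>k$, and $k$ was arbitrary.
\end{proof}

The linear bound is optimal up to its constant, since a single path can write $(a^{n-1},\varepsilon)$.

\begin{theorem}[Finiteness in logarithmic space]\label{thm:nl}
It is $\NL$-complete to decide whether a pair automaton has finite diameter, and whether two sequential transducers are
at finite distance.
\end{theorem}

\begin{proof}
The automaton is unbalanced exactly when some closed path of at most $n$ edges has nonzero lag, and such a path can be
guessed. Suppose it is balanced. Take the least state of each component as its base. The components and the values
$\delta(q)$ are then computed with the oracle.

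Fix a component of $m$ states and an integer $s$ with $|s|<4m$. A path with a mismatch at shift $s$ can be shortened on
the left until its first edge writes one of the two letters. Then $i=1$ or $j=1$, and $\delta(p)+i-j=s$ gives
$i,j\le5m$. So a mismatch is found by guessing $p$, $i$ and $j$, walking inside the component, counting letters up to $i$
and $j$, and recording the two letters. This is an $\NL$ computation. By Theorem~\ref{thm:finite} and
Lemma~\ref{lem:small}, it remains to check that each component has some $s$ in this range with no mismatch. That takes
logarithmic space with the oracle.

For hardness take a directed graph of out-degree at most two, with a source and a target. Replace the edges leaving the
target by one loop, and regard the graph as a deterministic automaton over $\{0,1\}$ that accepts at the target. Let the
first transducer write a letter on the loop and nothing elsewhere, and let the second write nothing. The distance is
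infinite if the target is reachable, and zero otherwise.
\end{proof}

The same theorem holds for every distance within a constant factor of $d$, such as the one that allows only insertions
and deletions.

A transducer is \emph{approximately functional} if some functional transducer with the same domain has, on every input,
an output within bounded edit distance of all its outputs~\cite{fjms}.

\begin{corollary}[Approximate functionality]\label{cor:functional}
Deciding whether a transducer is approximately functional is $\NL$-complete.
\end{corollary}

\begin{proof}
The property holds exactly when the product of the transducer with itself has finite diameter. One direction is the
triangle inequality. For the other, every rational relation contains a rational function with the same
domain~\cite{eilenberg}. For hardness take the union of the two transducers of the last proof.
\end{proof}

\section{The distance computed}\label{sec:value}

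\subsection{Short witnesses}

\begin{lemma}[Short witnesses]\label{lem:short}
If $\A$ is balanced and $\Delta(\A)>k$, then $\A$ accepts a pair at distance more than $k$ whose words have length
$O((k+1)^2(n+k))$.
\end{lemma}

\begin{proof}
Take an accepted pair with $d(u,v)>k$ and $|u|$ least, and an accepting path for it. Put $\bar D=\min(D,k+1)$. For
$k\le i\le|u|-n-k$ let $P(i)$ be the vector $(\bar D(i,i+h))_{|h|\le k}$, which is defined by Lemma~\ref{lem:lag}. Its
entries never decrease with $i$, by Lemma~\ref{lem:edit}(ii), so it changes at most $(2k+1)(k+1)$ times. It suffices to
show that $P(i_0)\ne P(i_1)$ whenever $i_1=i_0+3n+2k$.

Suppose $P(i_0)=P(i_1)$. Consider the states reached on writing the letter $u[i]$, for the $n+1$ values of $i$ from
$i_0+n+k$ to $i_0+2n+k$. Two of them coincide. Delete the closed path between them, and let $(u',v')$ be the accepted pair
that results. The deletion removes the same number $\ell\ge1$ of letters from both words, after a prefix of $u$ of length
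$A$ and a prefix of $v$ of length $B$. Here
\[
i_0+n+k\le A,\qquad A+\ell\le i_0+2n+k,\qquad |A-B|<n.
\]
By minimality $d(u',v')\le k$. Cut an optimal alignment of $u'$ and $v'$ after the position $i=i_1-\ell$ of $u'$. With
$D'$ the table of $(u',v')$, this gives an $h$ with $|h|\le k$ and
\[
D'(i,i+h)+d\bigl(u'[i+1..],\,v'[i+h+1..]\bigr)\le k.
\]
Since $i\ge A$ and $i+h\ge B$, the two suffixes here are $u[i_1+1..]$ and $v[i_1+h+1..]$. Since $i_0\le A$ and
$i_0+h\le B$, Lemma~\ref{lem:edit}(ii) gives
\[
D'(i,i+h)\ge D'(i_0,i_0+h)=D(i_0,i_0+h).
\]
The last value is thus at most $k$, so it equals $D(i_1,i_1+h)$. Substituting gives $d(u,v)\le k$, a contradiction.
\end{proof}

With Theorem~\ref{thm:finite}, a finite diameter is attained by words of length $O(n^3)$. In particular the label measure
of~\cite{ripple}, when bounded, is attained by an input of length polynomial in the dictionary written out. The bound
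given there is exponential.

\begin{lemma}[Few mismatches]\label{lem:few}
If $d(u,v)>k$, there is a set $S$ of at most $(2k+1)(k+1)$ pairs $(i,j)$, each with $u[i]\ne v[j]$, such that the
distance still exceeds $k$ when substitution is made free at every pair outside $S$.
\end{lemma}

\begin{proof}
Let $S$ consist of the pairs with $\bar D(i,j)>\bar D(i-1,j-1)$. By Lemma~\ref{lem:edit}(ii) their letters differ. They
lie on the $2k+1$ diagonals $|i-j|\le k$, at most $k+1$ on each. The table $D_S$ of the cheaper distance agrees with $D$
when $i=0$ or $j=0$. Elsewhere it obeys~\eqref{eq:rec} with $[(i,j)\in S]$ in place of $[u[i]\ne v[j]]$. Now
$\bar D(i,j)$ is at most each of $\bar D(i-1,j)+1$, $\bar D(i,j-1)+1$ and $\bar D(i-1,j-1)+[(i,j)\in S]$. Induction gives
$D_S\ge\bar D$.
\end{proof}

\subsection{The complexity of the value}

For $x\in\{0,1\}^K$ let $\enc(x)$ be the word obtained by replacing each bit $b$ by the block $0^K1b$.

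\begin{lemma}[Encoding]\label{lem:enc}
For $x,y\in\{0,1\}^K$, the distance $d(\enc(x),\enc(y))$ is the number $H$ of positions at which $x$ and $y$ differ.
\end{lemma}

\begin{proof}
Substitutions give the upper bound. If the distance were less than $H$, Lemma~\ref{lem:edit}(i) would give a block of
$\enc(x)$, at a differing position, that occurs in $\enc(y)$ displaced by some $h$ with $|h|<K$. The factor $01$ occurs in
an encoded word only where the $0^K$ of a block meets its $1$, and these places are $K+2$ apart. So $h=0$, and the two
bits agree after all.
\end{proof}

\begin{theorem}[The value]\label{thm:value}
For pair automata, and for two sequential transducers:
\begin{enumerate}
\item deciding $\Delta\le k$ is $\coNP$-complete, with $k$ in unary or in binary;
\item deciding $\Delta=k$ is $\DP$-complete;
\item for each fixed $k$, deciding $\Delta\le k$ is $\NL$-complete.
\end{enumerate}
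The value $\Delta$ is computed in polynomial time with $O(\log n)$ queries to $\NP$.
\end{theorem}

\begin{proof}
First test finiteness by Theorem~\ref{thm:nl}. If $\Delta$ is finite, then $\A$ is balanced and only the values $k<10n$
need a test. For those, Lemma~\ref{lem:short} gives a witness of polynomial length whenever $\Delta>k$. So $\Delta>k$ is
in $\NP$. This gives the upper bounds in parts 1 and 2, and binary search gives the last claim.

For part 3, guess the two lengths of a witness, a set $S$ as in Lemma~\ref{lem:few}, and the two distinct letters at each
of its pairs. For fixed $k$ this takes logarithmic space. Guess an accepting path edge by edge and check the lengths and
the letters against it. Then verify that the cheaper distance exceeds $k$, by evaluating the recurrence for $D_S$ on its
$2k+1$ central diagonals with values capped at $k+1$. The cheaper distance is at most the true one, so the test is sound,
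and by the two lemmas it is complete. Hardness is given by the construction in Theorem~\ref{thm:nl}.

For the other lower bounds let $\phi$ be a formula in conjunctive normal form with $\ell$ variables and $c\ge2$ nonempty
clauses, and put $K_\phi=(c-1)\ell$. We define two sequential transducers with the same finite domain. On the input $0$
they write $0^{K_\phi}$ and $01^{K_\phi-1}$. The other inputs are the words $1\alpha_1\cdots\alpha_c$ in which each
$\alpha_j\in\{0,1\}^\ell$ satisfies the $j$th clause. On these the first transducer writes $\alpha_1\cdots\alpha_{c-1}$,
and the second writes the bitwise complement of $\alpha_2\cdots\alpha_c$. The two outputs differ at all $K_\phi$ positions
exactly when $\alpha_1=\dots=\alpha_c$. So the largest number of differing positions is $K_\phi-1+\sigma_\phi$, where
$\sigma_\phi$ is one if $\phi$ is satisfiable and zero otherwise. The transducers have polynomial size, as they need to
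remember only their position and whether the current clause is already satisfied. After their outputs are encoded,
Lemma~\ref{lem:enc} makes this number their distance. This proves part 1.

For part 2 take two formulas $\phi$ and $\psi$. Run the construction for $\phi$, again for $\phi$, and then for $\psi$, on
three consecutive inputs, and encode the whole outputs. The distance is $2K_\phi+K_\psi-3+2\sigma_\phi+\sigma_\psi$. It
equals $2K_\phi+K_\psi-1$ exactly when $\phi$ is satisfiable and $\psi$ is not, and that problem is
$\DP$-complete~\cite{py}.
\end{proof}

\section{Conjugacy}\label{sec:conj}

Valid shifts do not decide conjugacy of a whole relation. The pairs $(a^iba^{j+k},a^{i+j}ba^k)$ form a rational relation,
and each pair is conjugate, but no bounded set of rotations serves them all. This section removes the rotation from the
problem.

\subsection{Six positions determine a cyclic word}

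\begin{lemma}[Gr\"unbaum and Moore~\cite{gm}, Pebody~\cite{pebody}]\label{lem:deck}
Let $f,g\colon\Z/N\to\Z$ satisfy
\[
\sum_x f(x+x_1)\cdots f(x+x_k)=\sum_x g(x+x_1)\cdots g(x+x_k)
\]
for all $k\le6$ and all $x_1,\dots,x_k\in\Z/N$. Then $g$ is a translate of $f$.
\end{lemma}

\begin{proof}
Put $\omega=e^{2\pi i/N}$ and $\hat f(\xi)=\sum_xf(x)\omega^{\xi x}$. Let $\xi_1+\dots+\xi_k=0$ with $k\le6$. Multiplying
the hypothesis by $\omega^{\xi_1x_1+\dots+\xi_kx_k}$ and summing over $x_1,\dots,x_k$ gives
$\prod_j\hat f(\xi_j)=\prod_j\hat g(\xi_j)$. The case $k=2$ gives $|\hat f|=|\hat g|$, so the two transforms have the same
support $S=-S$. On $S$ put $\theta=\hat g/\hat f$. Then $\theta(-\xi)=\theta(\xi)^{-1}$, and we have:
\begin{quote}
$(*)$ two lists of elements of $S$ with the same sum, and with at most six entries together, have the same product of
values of $\theta$.
\end{quote}
If $\xi$ and $\xi'$ generate the same subgroup, then $\hat f(\xi)$ and $\hat f(\xi')$ are Galois conjugates, because $f$
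is integer valued. So $S$ is the union of the sets of generators of certain subgroups $H$ of $\Z/N$.

Fix such an $H$. Every element of $2H$ is a sum of two generators of $H$. By the Chinese remainder theorem it suffices to
check this modulo each prime dividing $|H|$. Modulo an odd prime every residue is a sum of two nonzero ones, and modulo
two $0=1+1$. If $|H|$ is odd, then $2H=H$. If $|H|$ is even, every element outside $2H$ is a generator plus an element of
$2H$, hence a sum of three generators.

For $\eta\in H$ let $\chi_H(\eta)$ be the product of $\theta$ over such a list of two or three generators with sum $\eta$.
By $(*)$ this does not depend on the list, it equals $\theta$ on the generators, and $\chi_H(0)=1$. Let $\xi$ be a
generator. At least one of $\eta$ and $\eta+\xi$ lies in $2H$, so the list for $\eta$, the entry $\xi$ and the list for
$\eta+\xi$ have at most six entries together. Hence $\chi_H(\eta+\xi)=\chi_H(\eta)\theta(\xi)$, and $\chi_H$ is a
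character of $H$. Write $\chi_H(\eta)=\omega^{s_H\eta}$, with $s_H$ determined modulo $|H|$.

For two such subgroups, $(*)$ shows that $\chi_H$ and $\chi_{H'}$ agree on $H\cap H'$. That is,
$s_H\equiv s_{H'}$ modulo $\gcd(|H|,|H'|)$. Pairwise compatible congruences have a common solution $s$. Then
$\hat g(\xi)=\omega^{s\xi}\hat f(\xi)$ for every $\xi$, so $g(x)=f(x-s)$.
\end{proof}

\subsection{Traces}

The sums in Lemma~\ref{lem:deck} involve six positions at arbitrary distances. An automaton with six states can guess
those positions and record the distances in the weights of its loops. A trace then sums over its closed runs.

\begin{theorem}[Traces separate cyclic words]\label{thm:trace}
Two words $u$ and $v$ are conjugate exactly when $\tr M(u)=\tr M(v)$ for every monoid morphism
$M\colon\Sigma^*\to\Mat_6(\C)$.
\end{theorem}

\begin{proof}
Conjugate words have equal traces. Suppose conversely that all traces agree. Sending every letter to $2I$ shows that the
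words have the same length $N$, and we may assume $N\ge1$. Index their letters by $\Z/N$.

Fix $k\le6$, integers $1\le p_1<\dots<p_k\le N$ and letters $a_1,\dots,a_k$. We claim that the number
\begin{equation}\label{eq:count}
\#\{x\in\Z/N: u[x+p_t]=a_t\text{ for }t=1,\dots,k\}
\end{equation}
is the same for $u$ and for $v$. Take a weighted automaton whose states are the elements $t$ of $\Z/k$. State $t$ has a
loop of weight $z_t$ on every letter, and an arrow of weight $y$ from $t-1$ to $t$ reads the letter $a_t$ only. Its
transition matrices, padded with zeros to size six, are
\[
M(a)=\sum_{t}z_tE_{t,t}+y\sum_{t:\,a_t=a}E_{t-1,t},
\]
where $E_{s,t}$ are the matrix units. The polynomial $\tr M(u)$ is the total weight of the closed runs on $u$.

Put $g_t=p_{t+1}-p_t-1$, with $p_{k+1}=p_1+N$, and consider the coefficient of $y^kz_1^{g_1}\cdots z_k^{g_k}$. A closed
run with exactly $k$ arrows goes around the states once. Read cyclically, it stays at each state $t$ for one interval of
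time, in which it must take the loop $g_t$ times. So it is determined by the step $x+p_1$ at which it enters state $1$,
and it enters state $t$ at step $x+p_t$. It exists exactly when $u[x+p_t]=a_t$ for all $t$. The coefficient is
therefore~\eqref{eq:count}. The polynomials $\tr M(u)$ and $\tr M(v)$ agree at all complex values, and the claim follows.

Now assign distinct integers to the letters, so that $u$ and $v$ become functions $f,g\colon\Z/N\to\Z$. Each sum in
Lemma~\ref{lem:deck} is a linear combination of the numbers~\eqref{eq:count}, with $p_1,\dots,p_k$ the distinct values
among its offsets. The coefficients are the same for both words. So the lemma applies, and $v$ is a rotation of $u$.
\end{proof}

\subsection{Test paths}

Number the edges of $\A$. Order the paths by their number of edges, and those of equal length lexicographically. Replacing
a subpath by a smaller path with the same ends makes the whole path smaller. Call a path \emph{least} if it is the
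smallest one with its two ends. A \emph{test path} is an accepting path of the form
\[
\lambda_1e_1\lambda_2e_2\cdots\lambda_ce_c\lambda_{c+1},\qquad 0\le c\le71,
\]
in which each $e_j$ is an edge and each $\lambda_j$ is a least path, possibly empty.

\begin{lemma}[Test paths]\label{lem:test}
If every test path writes a conjugate pair, then $\A$ is conjugate.
\end{lemma}

\begin{proof}
Let $\pi$ be the smallest accepting path whose pair is not conjugate. We show that it is a test path. Let $\lambda_1$ be
its longest least prefix and $e_1$ the next edge, if there is one, and continue in the same way with the rest. This writes
$\pi=\pi_1\cdots\pi_c\lambda_{c+1}$, where $\pi_j=\lambda_je_j$ is not least. Let $\pi_j'$ be the least path with the ends
of $\pi_j$. Replacing any nonempty set of the $\pi_j$ by the corresponding $\pi_j'$ gives a smaller accepting path, whose
pair is conjugate.

By Theorem~\ref{thm:trace} some $M$ has $\tr M(u_\pi)\ne\tr M(v_\pi)$. This is an open condition, so we may take every
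$M(a)$ invertible. Put $\mu(\rho)=(M(u_\rho),M(v_\rho))$, an invertible element of the algebra
$\Mat_6(\C)\times\Mat_6(\C)$ of dimension $72$. Let $\tau(X,Y)=\tr X-\tr Y$.

For $0\le j\le c$ put $b_j=\mu(\pi_1\cdots\pi_j)$. Let $V_j$ be the span of the values of $\mu$ on the paths obtained from
$\pi_1\cdots\pi_j$ by at least one replacement, so that $V_0=0$. The linear form
\[
b\mapsto\tau\bigl(b\,\mu(\pi_{j+1}\cdots\pi_c\lambda_{c+1})\bigr)
\]
vanishes on $V_j$ and not at $b_j$. Hence $b_j\notin V_j$. For $j<c$ the space $V_{j+1}$ contains
$(V_j+\C b_j)\,\mu(\pi_{j+1}')$, and the last factor is invertible. So $\dim V_{j+1}\ge\dim V_j+1$. Since $V_c$ is a proper
subspace, $c\le\dim V_c\le71$.
\end{proof}

\begin{theorem}[Conjugacy in logarithmic space]\label{thm:conj}
It is $\NL$-complete to decide whether a rational relation, given by a pair automaton, is conjugate.
\end{theorem}

\begin{proof}
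A test path is determined by its two end states and its at most $71$ edges $e_j$. These descriptions can be enumerated in
logarithmic space. The least path from $p$ to $q$ is followed by always taking the first edge that lowers the distance to
$q$, which the oracle finds. So any requested letter of the two words of a test path is computed in logarithmic space with
the oracle. The words have length at most $72n$, and their rotations are compared with counters. By Lemma~\ref{lem:test}
this decides conjugacy. In the construction of Theorem~\ref{thm:nl} the product is conjugate exactly when the target is
unreachable, which gives hardness.
\end{proof}

The algorithm never evaluates a matrix. The traces serve only to bound the number of edges $e_j$.

\section{Free groups}\label{sec:free}

In a free group the letters $a$ and $a^{-1}$ must receive inverse matrices, so Theorem~\ref{thm:trace} does not apply
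directly. But whether a word is reduced depends only on its adjacent letters. A two-dimensional factor can test that
condition, and in the leading term of the trace it frees the two letters from each other.

\begin{theorem}[Traces separate conjugacy classes]\label{thm:free}
Let $F$ be a free group of finite rank. If $w,w'\in F$ satisfy $\tr\rho(w)=\tr\rho(w')$ for every homomorphism
$\rho\colon F\to\SL_{12}(\C)$, then they are conjugate. Moreover, there is a single such $\rho$ under which all conjugacy
classes of $F$ have distinct traces.
\end{theorem}

\begin{proof}
Let $\Sigma$ consist of the generators and their formal inverses, and write $\bar a$ for the inverse of the letter $a$. We
may assume that $w$ and $w'$ are cyclically reduced words over $\Sigma$.

Choose pairwise linearly independent vectors $e_a\in\C^2$, one for each $a\in\Sigma$. Let $P_a$ be the projection onto the
line of $e_a$ along the line of $e_{\bar a}$. Then $P_a+P_{\bar a}=I$ and $P_aP_{\bar a}=0$. Write $P_a=e_a\ell_a$ with
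$\ell_a$ a linear form. We have $\ell_a(e_b)=0$ exactly when $b=\bar a$. So for a nonempty cyclically reduced word
$w=a_1\cdots a_N$,
\[
\kappa(w):=\tr(P_{a_1}\cdots P_{a_N})=\ell_{a_1}(e_{a_2})\,\ell_{a_2}(e_{a_3})\cdots\ell_{a_N}(e_{a_1})\ne0.
\]
For the empty word put $\kappa=2$.

Let $M\colon\Sigma^*\to\SL_6(\C)$ be any monoid morphism, with no relation required between $M(a)$ and $M(\bar a)$. For
$t\ne0$ put
\[
\rho_t(a)=t\,P_a\otimes M(a)+t^{-1}P_{\bar a}\otimes M(\bar a)^{-1}.
\]
Then $\rho_t(a)\rho_t(\bar a)=(P_a+P_{\bar a})\otimes I=I$. The matrix $\rho_t(a)$ is similar to the block diagonal matrix
with blocks $tM(a)$ and $t^{-1}M(\bar a)^{-1}$, so its determinant is one. Hence $\rho_t$ defines a homomorphism
$F\to\SL_{12}(\C)$. The trace of $\rho_t(w)$ is a Laurent polynomial in $t$ of degree at most $|w|$, and its coefficient of
$t^{|w|}$ is
\[
\kappa(w)\,\tr M(w).
\]
By hypothesis the Laurent polynomials of $w$ and $w'$ coincide. Sending every letter to $I$ shows that $|w|=|w'|$ and
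$\kappa(w)=\kappa(w')\ne0$. It follows that $\tr M(w)=\tr M(w')$ for every $M\colon\Sigma^*\to\SL_6(\C)$.

Send one letter $a$ to $\mathrm{diag}(2,\frac12,1,1,1,1)$ and the others to $I$. A word with $j$ occurrences of $a$ then
has trace $2^j+2^{-j}+4$. So each letter occurs equally often in $w$ and $w'$, and the equality of traces survives when
the matrices are multiplied by scalars. It therefore holds for all invertible matrices, and by continuity for all
matrices. By Theorem~\ref{thm:trace}, $w$ and $w'$ are conjugate as words, and hence in $F$.

For the last claim let $r$ be the rank. The representations on which a given non-conjugate pair has equal traces form a
proper algebraic subset of the irreducible variety $\SL_{12}(\C)^r$. Countably many such subsets do not cover it.
\end{proof}

Adding an identity block gives the theorem in every dimension from twelve on.

\begin{corollary}[Small finite quotients]\label{cor:quotient}
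Fix the rank of $F$. Two non-conjugate elements of length at most $N$ have non-conjugate images in $\GL_{12}(\Z/p)$ under
some homomorphism, for a prime $p=O(N)$. They are thus non-conjugate in a finite quotient of $F$ of order $O(N^{144})$.
\end{corollary}

\begin{proof}
Give each generator a $12\times12$ matrix of indeterminates, and let $J$ be the product of the determinants of these
matrices. Writing each inverse as an adjugate divided by a determinant shows that
\[
Q=J^{N+1}\bigl(\tr w-\tr w'\bigr)
\]
is an integer polynomial divisible by $J$. Its degree is $O(N)$, and its coefficients are at most $2^{O(N)}$ in absolute
value. It is nonzero by Theorem~\ref{thm:free}. Fix a nonzero coefficient. By Chebyshev's estimates, for a large enough
constant $K$ the product of the primes $p$ with $\deg Q<p\le KN$ exceeds its absolute value. So one of these primes does
not divide it. Modulo that prime $Q$ is a nonzero polynomial of degree less than $p$, and it is therefore nonzero at some
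point over $\Z/p$. At that point the matrices are invertible and the two traces differ.
\end{proof}

\section{Related work}\label{sec:related}

The distance between transducers, its reduction to the diameter of a relation, and the criterion that finiteness means
conjugacy along all loops are due to Aiswarya, Manuel and Sunny~\cite{ams-edit}. Their companion paper~\cite{ams-conj}
describes conjugate sets of pairs closed under concatenation by a common witness, a word that conjugates all pairs at
once. A valid shift is the form this notion takes on a component. What Section~\ref{sec:finite} adds is the linear bound
on the shift and a test that works on the automaton itself. Mathew and Sunny~\cite{mathew} extend computability of the
distance to finite-valued transducers, and Filiot, Jecker, Madhur and Sunny~\cite{fjms} prove approximate functionality
and approximate determinisation decidable.

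The plan of Section~\ref{sec:finite}, with one shift per component, phases in a primitive word, and a bound obtained by
summing over components, is that of Nidh\"ogg's decision for the label measure~\cite{ripple}. That paper treats only the
automata that arise from byte-pair dictionaries. The use of lags is classical~\cite{frougny}, as are the squaring of a
transducer~\cite{squaring} and the search for a mismatch with counters~\cite{gurari}.

Dartois, H\'eam, Jecker and Vescovo~\cite{dhjv} study finiteness, thresholds and exact values for the Hamming distance,
and obtain the classes $\NL$, $\coNP$ and $\DP$. Theorem~\ref{thm:value} is the counterpart of their classification. Its
lower bounds are Hamming instances carried over by Lemma~\ref{lem:enc}. Its upper bounds must exclude every alignment, and
for this they use the monotone diagonals of Ukkonen~\cite{ukkonen}. The earlier robustness test of Samanta, Deshmukh and
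Chaudhuri~\cite{samanta} for the edit distance needs space exponential in the number of edits.

Plandowski~\cite{plandowski} built polynomial test sets for equality of morphisms by exchanging segments of a path
independently. Lemma~\ref{lem:test} applies that method to conjugacy, for which it needs a linear representation of fixed
dimension. Lemma~\ref{lem:deck} was found in crystallography~\cite{gm} and again in reconstruction theory~\cite{pebody}.
Its use to obtain such a representation appears to be new.

Anderson~\cite{anderson} surveys trace equivalence after Horowitz. Lawton, Louder and McReynolds~\cite{llm} study it in
higher dimensions. They show that a single representation separating all conjugacy classes would give finite quotients of
polynomial order, and their unconditional bound for free groups is superpolynomial. Theorem~\ref{thm:free} supplies the
representation. Reading a reduced word off the leading term of a degenerating family is a standard device for Schottky
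groups.

\section{Limitations}

For nondeterministic functional transducers the upper bounds assume equal domains. Testing that assumption is the
equivalence problem for nondeterministic automata, which is $\mathsf{PSPACE}$-complete. The complexity of approximate
determinisation and of the distance between finite-valued transducers is not determined here.

The constants were not optimized. The conjugacy test is polynomial, but its exponent rules out practical use, and the
exponent $144$ is surely far from the truth. Theorem~\ref{thm:free} shows that some dimension separates conjugacy classes
and does not find the least one. It says nothing about dimensions three to eleven, and Theorem~\ref{thm:trace} says
nothing about dimensions three to five.

\section{Conclusion}

Two transducers stay within bounded edit distance exactly when their product is balanced and has a valid shift in every
component, and this can be checked in nondeterministic logarithmic space. The distance is then linear in the product, and
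its exact value is $\DP$-complete to recognize. Conjugacy of a rational relation is as easy as finiteness, because six
dimensions suffice for traces to determine a cyclic word. Twice that number suffices for the conjugacy classes of a free
group.

\section*{Tools}

The proofs were found and written by a large language model. No program was run, and no statement depends on a
computation.

\end{document}
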